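\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ba}{\mathbf{a}}

\title{Nearly Tight Bounds on Learning Monotone DNF and XOS Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over the uniform distribution, $s$-term monotone DNF formulas can be learned to constant error in time $s^{O(\log s)}\cdot\mathrm{poly}(n)$, and XOS functions can be learned to $\ell_2$ error $\eps$ in time $2^{O(1/\eps^2)}\cdot n$. Both algorithms find the influential variables and then fit a low-degree polynomial to them. We show that this strategy is essentially optimal among statistical query (SQ) algorithms.
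\begin{itemize}
\item Learning $s$-term monotone DNF has SQ complexity $s^{\Omega(\log s/(\log\log s)^3)}$. The bound holds even for weak learning, with any advantage above a constant multiple of the $\log n/\sqrt n$ that can be achieved for all monotone functions.
\item Learning XOS functions with range $[0,1]$ has SQ complexity $2^{\tilde\Theta(1/\eps^2)}$. In this model, this closes the gap between $2^{\Omega(1/\eps)}$ and $2^{O(1/\eps^2)}$ left by Feldman and Vondr\'ak.
\end{itemize}
Under a subexponential circular LWE assumption, we also show that no polynomial-time algorithm of any kind learns monotone DNF over the uniform distribution with random classification noise. All of these results follow from a structural one: there is a small monotone DNF, rarely satisfied, whose falsifying assignments are $t$-wise independent to very high precision, with $t$ nearly as large as its width.
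\end{abstract}

\section{Introduction}
The influence of a variable on a monotone function is visible in its correlation with the label. This fact underlies the best algorithms for learning monotone classes from uniform random examples. They discard the variables of small influence and run the low-degree algorithm on the others. Servedio \cite{Ser04} used this strategy to learn $s$-term monotone DNF to constant error in time $s^{O(\log s)}\cdot \mathrm{poly}(n)$. O'Donnell and Servedio \cite{OS07} used it to learn monotone functions of total influence $I$ in time $2^{O(I^2)}\cdot\mathrm{poly}(n)$, which is polynomial for monotone decision trees.

Feldman and Vondr\'ak \cite{FV15} applied the strategy to XOS functions, the maxima of nonnegative linear functions. They proved that an XOS function with range $[0,1]$ is $\eps$-close in $\ell_2$ to a polynomial of degree $O(1/\eps)$ in $2^{O(1/\eps)}$ variables. Neither parameter can be improved. The resulting algorithm takes time $2^{O(1/\eps^2)}\cdot n$, while their lower bound is $2^{\Omega(1/\eps)}$.

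The exponent is quadratic in all three algorithms for the same reason: they examine every set of about $k$ variables out of $2^{O(k)}$. The question is whether monotonicity, having exposed the relevant variables, also helps to find out which of them interact. If it did, monotone DNF could be learned much faster than general DNF, and XOS functions might be learnable in time $2^{\tilde O(1/\eps)}$.

\subsection{Our Results}
We show that the exhaustive search is essentially unavoidable. Our unconditional results are in the statistical query (SQ) model of Kearns \cite{Kea98}, in which the three algorithms above can be implemented. The complexity of an SQ algorithm is the larger of its number of queries and its inverse tolerance.

Let $C$ be a sufficiently large constant. Let $\cC_n$ be the class of monotone DNF formulas on $n$ variables of width at most $C\log n\log\log n$ and size at most $n^{C\log\log n}$.

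\begin{theorem}\label{thm:sq}
Every SQ algorithm that learns $\cC_n$ over the uniform distribution with error at most $\frac12-C\frac{\log n}{\sqrt n}$ has complexity $n^{\Omega(\log n/\log\log n)}$.
\end{theorem}

The error bound is optimal up to the value of $C$. Indeed, every monotone function agrees with a constant, a single variable or the majority on a $\frac12+\Omega(\log n/\sqrt n)$ fraction of the inputs \cite{OW13}. The theorem has the following consequences, which Figure~\ref{fig:table} compares with the known bounds.

\begin{corollary}\label{cor:apps}
Over the uniform distribution, the SQ complexity of learning
\begin{enumerate}
\item $s$-term monotone DNF on $n\ge s$ variables with error $1/3$ is $s^{\Omega(\log s/(\log\log s)^3)}$;
\item monotone Boolean functions of total influence at most $I$ on $n\ge 2^I$ variables with error $1/3$ is $2^{\Omega(I^2/\log^3 I)}$;
\item XOS functions with range $[0,1]$ on $n\ge 2^{1/\eps}$ variables with $\ell_1$ or $\ell_2$ error $\eps$ is $2^{\Omega(\eps^{-2}/\log^3(1/\eps))}$.
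\end{enumerate}
\end{corollary}

\begin{figure}[h]
\centering
\begin{tabular}{||l||c|c|c||}\hline
Class of functions & earlier lower bound & this work & upper bound\\ \hline\hline
$s$-term monotone DNF & superpolynomial \cite{FG26} & $s^{\tilde\Omega(\log s)}$ & $s^{O(\log s)}$ \cite{Ser04}\\ \hline
monotone, influence $I$ & $2^{\Omega(I)}$ \cite{BBL98} & $2^{\tilde\Omega(I^2)}$ & $2^{O(I^2)}$ \cite{OS07}\\ \hline
XOS, error $\eps$ & $2^{\Omega(1/\eps)}$ \cite{FV15} & $2^{\tilde\Omega(1/\eps^2)}$ & $2^{O(1/\eps^2)}$ \cite{FV15}\\ \hline
\end{tabular}
\caption{\small SQ complexity over the uniform distribution, omitting $\mathrm{poly}(n)$ factors.\label{fig:table}}
\end{figure}

In particular, SQ algorithms of complexity $\mathrm{poly}(n)$ can handle at most $2^{O(\sqrt{\log n}(\log\log n)^{3/2})}$ terms. Servedio's algorithm handles $2^{O(\sqrt{\log n})}$.

Every SQ algorithm tolerates random classification noise \cite{Kea98}, but noise-tolerant algorithms are strictly more powerful \cite{BKW03}. Our second theorem applies to all of them. It uses a subexponential form of the assumption behind fully homomorphic encryption (Definition~\ref{def:lwe}).

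\begin{theorem}\label{thm:noise}
Let $\frac12<\kappa<1$, and assume that circular LWE is $2^{d^\kappa}$-hard. There is a noise rate $\frac12-n^{-O(1)}$ at which every algorithm that learns $\cC_n$ with error at most $\frac12-C\frac{\log n}{\sqrt n}$, from uniform examples with random classification noise, takes time $2^{\Omega((\log n/\log\log n)^{2\kappa})}$.
\end{theorem}

This time is superpolynomial in $n$, in the size $s=n^{C\log\log n}$, and in the inverse distance of the noise rate from $1/2$. If the assumption holds for every $\kappa<1$, the bound is $s^{(\log s)^{1-o(1)}}$. We do not prove hardness for arbitrary algorithms that receive noiseless examples.

\paragraph{Our techniques:}
The hard functions split the variables into hidden \emph{pools} of polylogarithmic size and take the OR, over the pools, of a fixed monotone DNF $G$. Each copy of $G$ is rarely satisfied. We construct $G$ so that a random point of $G^{-1}(0)$ is $t$-wise independent with identical marginals, up to a negligible error. Any $t$ variables then look the same whether or not they share a pool.

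The difficulty is that all Fourier coefficients of a monotone term have the same sign, so terms that are seldom satisfied together cannot cancel. We obtain cancellation from terms that are often satisfied together. Let $v$ be the Hamming weight of the input divided by its mean. An OR of about $m2^b$ random terms of length $b$ accepts with probability $1-\exp(-mv^b)$, and the derivatives of this function change sign. We make the formula rare by conjoining it with one random term of length $a$, which multiplies the probability by $(v/2)^a$. When $b/a$ is of order $\log a$, a \emph{positive} mixture of these functions turns out to be linear in $v$ up to an exponentially small error.

A formula sampled from this mixture has the right spectrum only up to an error that is inverse polynomial in its size. That is enough to reveal the pools. We remove the error with \emph{switches}, small subformulas that each adjust essentially one Fourier coefficient. A switch can make a very fine adjustment without using long terms, and this is what allows the application to XOS functions.

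For Theorem~\ref{thm:noise}, the pools are defined by Shamir shares \cite{Sha79} of an LWE secret. Every Fourier coefficient that depends noticeably on the secret involves enough shares to decrypt. This lets us generate noisy examples by homomorphic evaluation.

\paragraph{Organization:} Section~\ref{sec:prelims} fixes notation. The formula $G$ is constructed in Section~\ref{sec:gadget}. Theorems~\ref{thm:sq} and~\ref{thm:noise} are proved in Section~\ref{sec:lower}, and Corollary~\ref{cor:apps} in Section~\ref{sec:apps}.

\subsection{Related Work}
Monotone DNF can be learned in polynomial time with membership queries \cite{Val84}. With uniform examples alone, general DNF can be learned in quasi-polynomial time \cite{Ver90}. For monotone DNF, Feldman \cite{Fel12} improved the dependence of Servedio's bound on the error. Random monotone DNF formulas are learnable in polynomial time \cite{JLSW11}.

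The SQ lower bound for general DNF \cite{BFJ94} comes from parities of few variables, and Vardi \cite{Var26} recently derived the hardness of learning juntas and DNF from subexponential LWE. Hardness that comes from juntas does not transfer to our setting, because monotone juntas are easy to learn over the uniform distribution. Cryptographic hardness is known for richer classes of monotone circuits \cite{DLM08}. The lower bound of Blum, Burch and Langford \cite{BBL98} is information-theoretic and is therefore limited by the size of the formula.

Feldman, Lee and Servedio \cite{FLS11} proved superpolynomial SQ lower bounds for monotone formulas of depth 3, and for weak learning at depth 4. The closest work to ours is the very recent paper of Foroughmand-Araabi and Goliaei \cite{FG26}. Its main theorem states that no SQ algorithm of complexity $\mathrm{poly}(n,s)$ learns monotone DNF over the uniform distribution to a certain fixed error. The qualitative SQ impossibility is thus due to them. Theorem~\ref{thm:sq} determines the exponent up to $\log\log$ factors, holds at the optimal advantage, and bounds the width. Our proof does not use their result.

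Several ingredients have precedents. The random DNF is Talagrand's \cite{Tal96}. Matching low-order moments is a standard route to SQ lower bounds (e.g.\ \cite{DKS17}). Dachman-Soled et al.\ \cite{DFT15} showed that monotone functions can be \emph{close} to functions with vanishing low-degree spectrum, which gives lower bounds for agnostic learning. In our setting the formula itself must have the required spectrum. Our switches vary a monotone function on an antichain, in the spirit of the middle-layer embeddings of \cite{FLS11,FV15}. Setting them aside before a random construction follows the absorbing method \cite{RRS06}. Lemma~\ref{lem:eval} uses the ciphertext sanitization of Ducas and Stehl\'e \cite{DS16}.

\section{Preliminaries}\label{sec:prelims}
For a set $A$ of variables, $x_A=\prod_{i\in A}x_i$ is a \emph{term}. A monotone DNF is an OR of terms. Its \emph{size} is the number of terms and its \emph{width} is the largest number of variables in a term. We view formulas as $\zo$-valued functions, and the empty OR is $0$. A function is XOS if it has the form $\max_c\sum_i w_{ci}x_i$ with all $w_{ci}\ge0$. We write $|x|$ for the Hamming weight of $x$.

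\smallskip\noindent{\bf Fourier Analysis:}
Norms and expectations over inputs refer to the uniform distribution unless another is indicated. We put $\chi_i(x)=2x_i-1$, $\chi_S=\prod_{i\in S}\chi_i$ and $\hat g(S)=\E[g\chi_S]$. The low-degree part of $g$ is $g^{\le t}=\sum_{|S|\le t}\hat g(S)\chi_S$.

\smallskip\noindent{\bf Models of Learning:}
A statistical query to a target $f$ is a function $\psi:\zo^n\times\R\to[-1,1]$. With tolerance $\tau$, the oracle may return any number within $\tau$ of $\E[\psi(x,f(x))]$. Algorithms may be adaptive and randomized, and must succeed with probability $2/3$ for every target and every valid oracle. For Boolean targets we allow hypotheses $h:\zo^n\to[0,1]$, with error $\|h-f\|_1$. Adding irrelevant variables does not lower the SQ complexity, since they can be averaged out of the queries and of the hypothesis.

Under random classification noise, the algorithm receives uniform examples whose labels are flipped independently at a known rate. Its running time also bounds the time needed to evaluate its hypothesis.

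\section{A monotone DNF with $t$-wise independent zeros}\label{sec:gadget}
Throughout, $k$ is a sufficiently large integer. Let
\[
a=40k,\qquad b=\lceil 32a\ln a\rceil,\qquad M=4a,
\]
and let $L$ be the power of two with $a^4\le L<2a^4$. Let $t$ be the largest integer with $(256L)^t\le2^k$, so that $t=\Theta(k/\log k)$. Let $D\le(2L)^t$ be the number of subsets of $[L]$ of size at most $t$. Our goal in this section is the following statement.

\begin{theorem}\label{thm:gadget}
There are $\mu=\Theta(k2^{-21k})$, $0<\eta=O(k\mu/L)$ and a monotone DNF $G$ on $L$ variables, of width $O(k\log k)$ and size $2^{O(k\log k)}$, such that
\[
|\hat G(S)-\widehat{G^*}(S)|\le2^{-k^2}\quad\text{for all }|S|\le t,
\qquad\text{where}\quad G^*=1-(1-\mu)\prod_{i=1}^L(1-\eta\chi_i).
\]
\end{theorem}

Write $v=v(x)=2|x|/L=1+\frac1L\sum_i\chi_i(x)$. Call $x$ \emph{typical} if $|v-1|\le\frac1{2b}$. In that case $v^r\in[\frac12,2]$ for all $0\le r\le b$. By Hoeffding's inequality, $x$ is atypical with probability at most $2e^{-L/(8b^2)}\le2^{-3a}$.

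A \emph{random term of length $r$} is the conjunction of $r$ variables drawn uniformly with replacement. It accepts $x$ with probability $(v/2)^r$. Let $\Theta_m$ be the OR of a Poisson number, with mean $m2^b$, of independent random terms of length $b$. It accepts $x$ with probability $1-e^{-mv^b}$.

\paragraph{A positive mixture that is linear.}
We start with the one-dimensional statement that provides the cancellation.

\begin{lemma}\label{lem:linear}
For every integer $r\in[a,2a]$ there are $c_r\in[\frac13,1]$, $\alpha_r=\Theta(\log a)$, $\beta_r\in(0,b]$ and a nonnegative measure $\lambda_r$ on $(0,M]$ of total mass $O(a)$, such that for $|v-1|\le\frac1{2b}$,
\[
\left|v^r\Big(c_r+\int(1-e^{-mv^b})\,d\lambda_r(m)\Big)-\alpha_r-\beta_r(v-1)\right|\le2^{-a}.
\]
\end{lemma}

\begin{proof}
Let $u=v^b\in[\frac12,2]$ and $g_u(m)=(1-e^{-mu})/m$. We first find a signed solution. For $m>0$ put
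\[
\xi=\Big(\frac m{2M}\Big)^{1/b},\qquad \Phi(m)=b(\xi^{r-1}-\xi^r),\qquad
\varphi(m)=-m\Phi'(m)=\xi^{r-1}\big(1-r(1-\xi)\big).
\]
Since $\Phi$ vanishes at $0$ and at $2M$, integration by parts gives
\[
\int_0^{2M}g_u\varphi\,dm=\int_0^{2M}ue^{-mu}\Phi\,dm .
\]
For $m\ge2M$ we have $|\Phi(m)|\le bm/(2M)$. Extending the last integral to infinity therefore changes it by at most $2be^{-M}$. Moreover, $\int_0^\infty ue^{-mu}\xi^j\,dm=\kappa_jv^{-j}$, where $\kappa_j=\Gamma(1+j/b)(2M)^{-j/b}$ lies in $(0,1]$ for $0\le j\le b$. Hence
\begin{equation}\label{eq:signed}
\left|v^r\int_0^{2M}g_u\varphi\,dm-b(\kappa_{r-1}v-\kappa_r)\right|\le4be^{-M}.
\end{equation}
We set $\beta_r=b\kappa_{r-1}$ and $\alpha_r=b(\kappa_{r-1}-\kappa_r)$.

Next we show that $\varphi$ is negative only very close to $0$. On $(0,2M]$ we have $0\le r(1-\xi)\xi^{r-1}\le1-\xi^r$, and so $|\varphi|\le1$. For $\frac1{3a^2}\le m\le2M$,
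\[
1-\xi\le\frac{\ln(2M/m)}b\le\frac{4\ln a}b\le\frac1{4r},
\]
and so $\varphi(m)\ge(3/4)^2>1/2$.

We now trade the negative part for a small polynomial with the same low moments. Let $p=\max\{\frac12-\varphi,0\}$ on $(0,2M]$. This function is supported on $(0,\frac1{3a^2}]$ and has integral at most $\frac1{2a^2}$. Let $p^*$ be its orthogonal projection in $L_2[0,1]$ onto the polynomials of degree less than $a$, extended by zero outside $[0,1]$. The orthonormal Legendre polynomial of degree $j$ on $[0,1]$ is bounded by $\sqrt{2j+1}$. Therefore $|p^*|\le\sum_{j<a}(2j+1)\int p\le\frac12$.

It follows that $\tilde\varphi=\varphi+p-p^*$ takes values in $[0,\frac32]$ and equals $\varphi$ on $(1,2M]$. On $[0,1]$, the function $g_u$ is within $2^{a+1}/(a+1)!$ of its Taylor polynomial of degree $a-1$. The difference $p-p^*$ is orthogonal to that polynomial, and $\int|p-p^*|\le1$. So replacing $\varphi$ by $\tilde\varphi$ changes the integral in \eqref{eq:signed} by at most $2^{a+1}/(a+1)!$.

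Finally, let $\lambda_r$ have density $\tilde\varphi(m)/m$ on $[4^{-a},M]$, so that its mass is $O(a)$. Let
\[
c_r=\int_M^{2M}\frac{\varphi(m)}m\,dm\in\left[\tfrac12\ln2,\ \ln2\right].
\]
Dropping the range $m<4^{-a}$ changes the integral by at most $3\cdot4^{-a}$. Replacing $1-e^{-mu}$ by $1$ on $[M,2M]$ changes it by at most $e^{-2a}$. After multiplication by $v^r\le2$, all the errors together are below $2^{-a}$. Taking $v=1$, and using $\tilde\varphi\ge\frac12$ on $(1,M]$ and $\tilde\varphi\le\frac32$, we get $\alpha_r=\Theta(\log M)=\Theta(\log a)$.
\end{proof}

The constants $c_r$ correspond to single random terms. By reweighting these terms we can move the expected low-degree spectrum slightly in any direction.

\begin{lemma}\label{lem:mixture}
There are $\alpha=\Theta(k)$ and $0<\beta=O(k^2)$ with the following property. For every $g:\zo^L\to\R$ with $\|g\|_1\le2^{-3k}$, there is a random monotone DNF $\cM$ of width at most $2a+b$ and expected size at most $M2^b$ such that
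\begin{enumerate}
\item $\E_\cM[\cM^{\le t}]=2^{-a-k}\big(\alpha+\beta(v-1)+g^{\le t}\big)$;
\item $\Pr_\cM[\cM(x)=\cM(x')=1]\le(|x\wedge x'|/L)^a$ for all $x,x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define a measure $\lambda$ on formulas as follows. For each $r=a,\dots,a+t$, let $T_r$ be a random term of length $r$. Include the law of $T_r$ with weight $2^{r-a}c_r$. Include the law of $T_r\wedge\Theta_m$, with independent factors, with weight $2^{r-a}d\lambda_r(m)$. The total mass of $\lambda$ is $O(a2^t)\le2^{k-1}$.

Let $W(x)=2^a\int\cM(x)\,d\lambda(\cM)$, $\alpha=\sum_r\alpha_r$ and $\beta=\sum_r\beta_r$. Then $\alpha=\Theta(t\log a)=\Theta(k)$ and $\beta\le(t+1)b=O(k^2)$. We apply Lemma~\ref{lem:linear} on typical inputs and use $0\le W\le2^{a+k}$ on the others. This gives $\|W-\alpha-\beta(v-1)\|_1\le(t+2)2^{-a}$. Thus the function
\[
g'=\alpha+\beta(v-1)+g-W
\]
satisfies $\|g'\|_1\le2^{1-3k}$.

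A polynomial $P$ of degree at most $t$ has $\|P\|_\infty^2\le D\|P\|_2^2$. Hence
\[
\E[P^2v^a]\ge\tfrac12(1-D2^{-3a})\|P\|_2^2\ge\tfrac13\|P\|_2^2 .
\]
So the map $P\mapsto(Pv^a)^{\le t}$ is invertible on such polynomials, and its inverse has $\ell_2$ operator norm at most $3$. Choose $P$ with $(Pv^a)^{\le t}=(g')^{\le t}$, and write $P=\sum_{|Q|\le t}p_Qx_Q$. Then
\[
\sum_Q|p_Q|\le3^t\sqrt D\,\|P\|_2\le3^{t+1}D\|g'\|_1\le\frac1{3L^t}.
\]

Let $\lambda'=\lambda+\sum_Qp_Q\cdot\mathrm{law}(x_Q\wedge T_a)$. Passing from $\lambda$ to $\lambda'$ adds $Pv^a$ to $W$. As measures,
\[
\mathrm{law}(x_Q\wedge T_a)\le L^{|Q|}\,\mathrm{law}(T_{a+|Q|})\le3L^t\lambda,
\]
so $0\le\lambda'\le2\lambda$. Draw $\cM$ from $2^{-k}\lambda'$, and put the remaining probability on the empty formula. This gives the first property.

Apart from the empty formula, the law of $\cM$ is dominated by $2^{1-k}\lambda$, which has mass at most $1$. This gives the bounds on width and size. It also gives the second property, because a formula from a component of $\lambda$ accepts both $x$ and $x'$ only if its term $T_r$ accepts $x\wedge x'$.
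\end{proof}

\paragraph{Switches.}
Let $\rho=1/(16L)$. We measure errors in the low-degree spectrum by
\[
\|g\|_\rho=\sum_{|S|\le t}\rho^{|S|}|\hat g(S)|.
\]
Since $\sum_S\rho^{|S|}=(1+\rho)^L\le2$, we have $\|g\|_\rho\le2\|g\|_1$.

\begin{lemma}\label{lem:switch}
Let $S,A,R\subseteq[L]$ be disjoint, with $|S|\le t$ and $|A|+|R|\le L/2$. Let $c=2^{-|A|-|R|}16^{-|S|}$. There are monotone DNF formulas $N^+,N^-\le x_A$, of width at most $|A|+5t$ and size at most $L+32^t$, that differ only on inputs that are zero on all of $R$ and satisfy
\[
\|N^+-N^--c\chi_S\|_\rho\le c\rho^{|S|}/8 .
\]
\end{lemma}

\begin{proof}
Define $\delta:\zo^5\to\{-1,0,1\}$ to be $1$ at $11100$ and $00011$, $-1$ at $01010$ and $00101$, and $0$ elsewhere. These four points form an antichain. Direct computation gives $\delta^{\le1}=\chi_1/16$. Each of the $26$ coefficients of higher degree is at most $1/8$ in absolute value.

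For each $i\in S$ take a copy of $\delta$ whose first variable is $x_i$. Its other four variables lie outside $S\cup A\cup R$ and are not used by any other copy. Let $\delta_S$ be the product of these copies. It is a function on $\zo^{5|S|}$ whose support is again an antichain.

Let $g^\pm(y)=1$ if $\delta_S(y)=\pm1$ or $y$ lies strictly above a point of the support, and let $g^\pm(y)=0$ otherwise. Both functions are monotone, and $g^+-g^-=\delta_S$. (For $S=\emptyset$ they are the constants $1$ and $0$.) Put
\[
N^\pm=x_A\wedge\Big(g^\pm\vee\bigvee_{i\in R}x_i\Big).
\]
The bounds on width and size are immediate, and
\[
N^+-N^-=2^{-|A|-|R|}\,\delta_S\prod_{i\in A}(1+\chi_i)\prod_{i\in R}(1-\chi_i).
\]
The factors depend on disjoint sets of variables. So the coefficient of $\chi_S$ is $c$, and the $\rho$-weighted sum of the absolute values of all the coefficients is at most
\[
c\rho^{|S|}(1+52\rho)^{|S|}(1+\rho)^{L/2}\le c\rho^{|S|}e^{1/16}\le\tfrac98c\rho^{|S|}.\qedhere
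\]
\end{proof}

We call such a pair a \emph{switch} with positions $+$ and $-$. Enlarging $R$ scales down its effect without increasing its width.

We need one more estimate. Let $y\in\zo^L$ have independent coordinates, all but at most $a$ of which have mean at most $p$, where $p\ge\frac14$. Then for $r\le2a$,
\begin{equation}\label{eq:moment}
\E[(|y|/L)^r]\le(p+3a/L)^r\le2p^r .
\end{equation}
To see this, draw $r$ random coordinates one at a time. Given that the earlier ones equal $1$, the next one equals $1$ with probability at most $p+3a/L$.

\begin{proof}[Proof of Theorem~\ref{thm:gadget}]
Let $\theta=2^{-21k}$, $\mu=\theta\alpha$ and $\eta=\theta\beta/((1-\mu)L)$. These have the stated orders of magnitude, and pointwise
\begin{equation}\label{eq:target}
G^*=\theta\big(\alpha+\beta(v-1)\big)+O(\theta^2k^4).
\end{equation}

\emph{Step 1: reserving switches.} For every $S$ with $|S|\le t$ and every integer $0\le r<k^2$, we create $8D$ switches of \emph{type} $(S,r)$. Half of them start in each position. There are $8k^2D^2\le2^{2k}$ switches in all.

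Each switch gets its own set $A\subseteq[L]\setminus S$ of size $27k$, in such a way that any two of these sets share at most $20k$ elements. The sets can be chosen greedily, since a random choice violates the condition for a given earlier set with probability at most $2^{27k}(54k/L)^{20k}<2^{-2k}$. A switch of type $(S,r)$ uses any set $R$ disjoint from $S\cup A$ with
\[
|R|=r+(t-|S|)\log_2(256L)\le k^2+k .
\]
With this choice, its constant $c$ satisfies
\[
c\rho^{|S|}=\Delta_r,\qquad\text{where }\Delta_r=2^{-27k-r}(256L)^{-t}\ge2^{-28k-r}.
\]
Let $N$ be the OR of all the switches in their initial positions. Then $\|N\|_1\le2^{-25k}$.

\emph{Step 2: sampling.} By \eqref{eq:target}, the function $g=(G^*-N)/\theta-\alpha-\beta(v-1)$ has $\|g\|_1\le2^{-3k}$. Draw $Z=2^{20k}$ independent formulas $\cM_1,\dots,\cM_Z$ from Lemma~\ref{lem:mixture} for this $g$. Let $X$ be their sum and $Y$ their OR. Since $Z2^{-a-k}=\theta$, the expectation of $X^{\le t}$ is $(G^*-N)^{\le t}$.

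We use the second property in Lemma~\ref{lem:mixture} together with \eqref{eq:moment}. With $p=\frac14$ they show that each Fourier coefficient of $\cM_i$ has second moment at most $2\cdot4^{-a}$. This gives the first bound below. The other two use $x=x'$ and $p=\frac12$:
\begin{align*}
\E\|X+N-G^*\|_\rho&\le2\sqrt{2Z}\,2^{-a}\le3\cdot2^{-30k},\\
\E\|X-Y\|_1&\le\tbinom Z2\,\E_x[(|x|/L)^{2a}]\le2^{-40k},\\
\E\sum_{\text{switches}}\Pr_x[Y=1\mid x_A=1]&\le2^{2k}\cdot Z\cdot2^{1-a}=2^{1-18k}.
\end{align*}
The expected size of $Y$ is at most $ZM2^b$. By Markov's inequality, we can fix an outcome in which each of these four quantities is at most five times its bound.

Start with $G=Y\vee N=Y+N-YN$. Since $\|YN\|_1\le2^{-27k}\cdot10\cdot2^{-18k}$, we have $\|G-G^*\|_\rho\le2^{-29k}\le4D\Delta_0$.

\emph{Step 3: the effect of one flip.} Consider a switch of type $(S,r)$. Let $G'$ be the OR of $Y$ and all the other switches, in any positions. Then
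\[
\Pr[G'=1\mid x_A=1]\le10\cdot2^{-18k}+2^{2k}2^{-7k}\le2^{-4k}.
\]
Since $G'$ is monotone, the bound remains true if we also condition on $x$ being zero on $R$. Flipping the switch changes $G$ by $\pm(N^+-N^-)(1-G')$, and
\[
\|(N^+-N^-)G'\|_\rho\le2\cdot2^{-|A|-|R|}2^{-4k}\le2^{1-3k}\Delta_r\le\Delta_r/8 .
\]
By Lemma~\ref{lem:switch}, the flip therefore changes $G$ by $\pm\Delta_r\rho^{-|S|}\chi_S$, up to an error of at most $\Delta_r/4$ in $\|\cdot\|_\rho$. The sign is determined by the initial position.

\emph{Step 4: correction.} We perform rounds $r=0,\dots,k^2-1$, maintaining $\|G-G^*\|_\rho\le4D\Delta_r$ at the start of round $r$. At that time let
\[
e_S=\rho^{|S|}\big(\widehat{G^*}(S)-\hat G(S)\big),\qquad n_S=\lfloor|e_S|/\Delta_r\rfloor .
\]
The invariant gives $\sum_Sn_S\le4D$. For each $S$, flip $n_S$ switches of type $(S,r)$ in the direction of the sign of $e_S$. Enough switches are available, since this type has not been used before. Rounding leaves an error of at most $D\Delta_r$, and the errors of the flips add at most $4D\cdot\Delta_r/4$. The total is $2D\Delta_r=4D\Delta_{r+1}$, as required.

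At the end, every coefficient of $G-G^*$ of degree at most $t$ has absolute value at most $4D\Delta_{k^2}\rho^{-t}\le2^{-k^2}$. The width of $G$ is at most $2a+b$, and its size is at most $5ZM2^b+2^{2k}(L+32^t)=2^{O(k\log k)}$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}
Let $B$ be any integer within $2^k$ of $(\ln2)/\mu$, and let $n=BL$. Then $n=\Theta(k^32^{21k})$ and $\eta n=O(k)$. It suffices to prove the theorems for these $n$. The values of $n$ for consecutive $k$ differ by a bounded factor, so the general case follows by adding irrelevant variables.

Let $\pi$ be a partition of the variables into $B$ ordered pools of size $L$. Write $x^c\in\zo^L$ for the restriction of $x$ to pool $c$. The hard functions are
\[
f_\pi(x)=\bigvee_cG(x^c),
\]
and they belong to $\cC_n$. Put $F=1-G$, $F_0=1-G^*$ and $H=F-F_0$. Thus $|H|\le2$, and $|\hat H(S)|\le2^{-k^2}$ for $|S|\le t$. We compare $1-f_\pi=\prod_cF(x^c)$ with
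\[
F^*(x)=\prod_cF_0(x^c)=(1-\mu)^B\prod_{i=1}^n(1-\eta\chi_i(x)),
\]
which does not depend on $\pi$. Since $(1-\mu)^B=\frac12\pm O(2^k\mu)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:flat}
\|F^*-\tfrac12\|_1\le O(2^k\mu)+\sqrt{(1+\eta^2)^n-1}=O(\log n/\sqrt n).
\end{equation}

\subsection{Statistical queries}
Let $\tau=n^{-t/8}$, and note that $\log(1/\tau)=o(k^2)$.

\begin{lemma}\label{lem:query}
For every $\psi:\zo^n\to[-1,1]$ and a uniformly random $\pi$,
\[
\Pr_\pi\Big[\big|\E[\psi\cdot(1-f_\pi-F^*)]\big|>\tau/2\Big]\le80n^{-t/4}.
\]
\end{lemma}

\begin{proof}
Let $\cP$ be the product distribution, on $L$ or on $n$ variables, in which each $\chi_i$ has mean $-\eta$. In this proof we expand functions in its orthonormal basis $\phi_S=\prod_{i\in S}(\chi_i+\eta)/\sqrt{1-\eta^2}$. The \emph{weight} of a family of sets is the sum of their squared coefficients.

Let $\cL=F/\big(\E[F]\prod_{i\le L}(1-\eta\chi_i)\big)$. This is the density, relative to $\cP$, of the uniform distribution on $G^{-1}(0)$. Let $\cL_\pi(x)=\prod_c\cL(x^c)$. Since $|\E[F]^B-(1-\mu)^B|\le B2^{-k^2}$,
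\begin{equation}\label{eq:change}
\big|\E[\psi\cdot(1-f_\pi-F^*)]\big|\le\big|\E_\cP[\psi\cdot(\cL_\pi-1)]\big|+B2^{-k^2}.
\end{equation}
Write $\E_\cP[\cL^2]=1+\zeta$. We have $1+\zeta\le\E[F]^{-2}(1-\eta^2)^{-L}$, and therefore
\[
\E_\cP[\cL_\pi^2]=(1+\zeta)^B\le5,\qquad B\zeta\le4 .
\]
The coefficient of $\cL_\pi$ at $S$ is the product of the coefficients of $\cL$ at the intersections of $S$ with the pools. We split the nonempty sets $S\subseteq[n]$ into three families.

The first family consists of the sets that meet some pool in at least $1$ and at most $t$ elements. Let $Q\subseteq[L]$ with $1\le|Q|\le t$. Then $\E[F_0\phi_Q]=0$, so the coefficient of $\cL$ at $Q$ is $\E[H\phi_Q]/\E[F]$. The absolute values of the coefficients of $\phi_Q$ in the parity basis sum to at most $2$. So this coefficient is at most $4\cdot2^{-k^2}$ in absolute value. The weight of the first family in $\cL_\pi$ is thus at most $5B\cdot16D4^{-k^2}\le2^{-k^2}$.

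The second family consists of the other sets that meet more than $k^2$ pools. Its weight in $\cL_\pi$ is at most $\sum_{j>k^2}(B\zeta)^j/j!\le2^{-k^2}$.

Let $\mathcal S_\pi$ be the family of the remaining sets. If $S\in\mathcal S_\pi$, then $|S|\le k^2L$, and the pool of the smallest element of $S$ contains at least $t$ other elements of $S$. So for every fixed $S$,
\[
\Pr_\pi[S\in\mathcal S_\pi]\le(k^2L)^t(L/n)^t\le n^{-t/2}.
\]
Let $w_\pi$ be the weight of $\mathcal S_\pi$ in $\psi$. By Parseval's identity, $\E_\pi[w_\pi]\le n^{-t/2}$. By the Cauchy--Schwarz inequality, the right side of \eqref{eq:change} is at most
\[
\sqrt{5w_\pi}+2\cdot2^{-k^2/2}+B2^{-k^2}\le\sqrt{5w_\pi}+\tau/4 .
\]
Finally, Markov's inequality gives $\Pr[5w_\pi>\tau^2/16]\le80n^{-t/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
Consider an algorithm that makes at most $1/\tau$ queries of tolerance $\tau$, and fix its random bits. For a Boolean target $f$,
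\[
\E[\psi(x,f(x))]=\E[\psi(x,1)]+\E\big[(\psi(x,0)-\psi(x,1))(1-f(x))\big].
\]
Answer each query by this formula with $F^*$ in place of $1-f$. The resulting queries and the hypothesis $h$ do not depend on $\pi$.

Apply Lemma~\ref{lem:query} to $(\psi(x,0)-\psi(x,1))/2$ for each query $\psi$, and also to $2h-1$. With probability $1-O(n^{-t/8})$ over $\pi$, all the answers are valid for $f_\pi$ and
\[
\|h-f_\pi\|_1=\tfrac12+\E[(2h-1)(\tfrac12-f_\pi)]\ge\tfrac12-\tfrac\tau2-\|F^*-\tfrac12\|_1 .
\]
By \eqref{eq:flat}, this exceeds $\frac12-C\log n/\sqrt n$ when $C$ is large.

Now average over the random bits. There is a $\pi$ for which the algorithm fails with probability $1-o(1)$ against the oracle that gives the above answers whenever they are valid. So every successful algorithm has complexity greater than $1/\tau=n^{\Omega(\log n/\log\log n)}$.
\end{proof}

\subsection{Learning with classification noise}
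Let $C_0$ be a sufficiently large constant, and let $q$ be the least prime above $d^{C_0}$. An \emph{LWE matrix} \cite{Reg09} for a secret $\sigma\in\Z_q^d$ has independent columns $(\ba,\langle\ba,\sigma\rangle+e)$. Here $\ba\in\Z_q^d$ is uniform, and $e$ is a discrete Gaussian of width $\sqrt d$ truncated to $[-d,d]$. Let $\mathbf G=I_{d+1}\otimes(1,2,\dots,2^{\lceil\log_2q\rceil-1})$.

\begin{definition}\label{def:lwe}
A \emph{real} instance consists of a matrix $\mathbf A_0$ with $d^2$ columns and the matrices $\mathbf A_i+\sigma^{(i)}\mathbf G$. Here $\sigma$ is uniform, $\sigma^{(1)},\sigma^{(2)},\dots$ are its bits, and $\mathbf A_0,\mathbf A_1,\dots$ are independent LWE matrices for $\sigma$. A \emph{null} instance consists of uniform matrices of the same dimensions. Circular LWE is \emph{$2^{d^\kappa}$-hard} if, for all large $d$, no circuit of size $2^{d^\kappa}$ distinguishes the two with advantage $1/3$.
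\end{definition}

A real instance is a public key of the Gentry--Sahai--Waters scheme together with an encryption of its secret key. The known attacks take time $2^{\Omega(d)}$.

The \emph{phase} of $(\ba,y)\in\Z_q^d\times\Z_q$ is $y-\langle\ba,\sigma\rangle$. The pair \emph{encrypts} a bit $m$ with noise $e$ if its phase is $m\lfloor q/2\rfloor+e$. We use bootstrapping with a polynomial modulus in the following form.

\begin{theorem}[\cite{Gen09,GSW13,BV14}]\label{thm:fhe}
There is a deterministic polynomial-time algorithm that, given a real instance and a Boolean circuit $\Phi$, outputs an encryption of $\Phi(\sigma)$ with noise at most $q/100$ in absolute value.
\end{theorem}

Let $\omega=e^{2\pi i/q}$. Complex numbers below are computed to $3d$ bits of precision. The rounding errors are absorbed in the stated statistical distances.

\begin{lemma}\label{lem:eval}
There is a randomized polynomial-time algorithm that takes an instance and a circuit computing a function $\Psi:\Z_q^d\to\mathbb C$ with $|\Psi|\le1$. It outputs $\ba\in\Z_q^d$ and $z\in\mathbb C$ with $|z|\le1$. With probability $1-o(1)$ over the instance, there is a number $\gamma$, depending only on the instance, such that the following holds for every $\Psi$, up to statistical distance $2^{-d}$:
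\[
\ba\text{ is uniform},\qquad\E[z\mid\ba]=\tfrac\gamma2\,\Psi(\sigma)\,\omega^{\langle\ba,\sigma\rangle}.
\]
For real instances $\mathrm{Re}\,\gamma\in[\frac12,1]$, and for null instances $\gamma=0$.
\end{lemma}

\begin{proof}
Following \cite{DS16}, we \emph{wash} a ciphertext $(\ba,y)$ as follows. Apply Theorem~\ref{thm:fhe} to the circuit that maps $\sigma$ to the decryption of $(\ba,y)$. Add $\mathbf A_0\mathbf r$ for a uniform $\mathbf r\in\zo^{d^2}$. Then add a uniform integer from $[-q/10,q/10]$ to the last coordinate. On a real instance, washing preserves the encrypted bit and leaves noise at most $q/100+d^3+q/10\le q/8$.

The vector $\mathbf r$ has $d^2$ bits of entropy, and the phase of $\mathbf A_0\mathbf r$ takes at most $q$ values. By the leftover hash lemma and Markov's inequality, the following therefore holds for all but a $2^{-d}$ fraction of real instances. Up to statistical distance $4^{-d}$, the first $d$ coordinates of $\mathbf A_0\mathbf r$ are uniform and independent of its phase.

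Fix such an instance. For any two encryptions of the same bit, the phases produced by Theorem~\ref{thm:fhe} differ by at most $q/50$. So the results of washing them are at statistical distance at most $1/4$. By coupling, after $d$ washes they are at distance at most $4^{-d}$. Consequently there are laws $\mathcal E_0,\mathcal E_1$ with the following property. Up to distance $2\cdot4^{-d}$, washing any encryption of $m$ a total of $d$ times gives a uniform $\ba$ and an independent phase with law $\mathcal E_m$. The numbers $\gamma_m=(-1)^m\E_{e\sim\mathcal E_m}[\omega^e]$ have real part at least $1/2$, because the noise is at most $q/8$.

The algorithm picks $u\in\{1,i,-1,-i\}$ uniformly. By comparing $\mathrm{Re}(\bar u\Psi(\sigma))$ with a random threshold, it forms a circuit whose output bit $m$ satisfies $\E[(-1)^m\mid u]=\mathrm{Re}(\bar u\Psi(\sigma))$. It computes an encryption of $m$ and washes it $d$ times, obtaining $(\ba,y)$. It outputs $\ba$ and $z=u\omega^y$.

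Let $\gamma=(\gamma_0+\gamma_1)/2$. Then $(-1)^m\gamma_m=(\gamma_0-\gamma_1)/2+(-1)^m\gamma$. Since $\E[u]=0$ and $\E[u\,\mathrm{Re}(\bar u\Psi)]=\Psi/2$, the stated formula follows.

For all but a $2^{-d}$ fraction of null instances, $\mathbf A_0\mathbf r$ is within $4^{-d}$ of uniform on $\Z_q^{d+1}$. Then $(\ba,y)$ is nearly uniform and independent of $u$, which gives $\gamma=0$.
\end{proof}

We now tie the pools to the secret. Let $\ell=\lfloor k/(4C_0\log_2k)\rfloor$ and $d=t\ell=\Theta(k^2/\log^2k)$. Then $L<q$ and $q^\ell\le2^k$, so we may take $B$ to be a multiple of $q^\ell$. Index the pools by $\mathcal I=\Z_q^\ell\times[B/q^\ell]$. Arithmetic on $\mathcal I$ refers to the first component.

Write $\sigma=(\sigma_0,\dots,\sigma_{t-1})$ with $\sigma_e\in\Z_q^\ell$, and let $\sigma[j]=\sum_e\sigma_ej^e$ for $j\in[L]$. By interpolation, for every $J\subseteq[L]$ of size $t$ and every $\ba$, we can compute vectors $\ba_j\in\Z_q^\ell$ such that
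\begin{equation}\label{eq:shares}
\langle\ba,\sigma\rangle=\sum_{j\in J}\langle\ba_j,\sigma[j]\rangle\qquad\text{for all }\sigma .
\end{equation}
The variables are the pairs $(j,p)\in[L]\times\mathcal I$, and we call $j$ the \emph{row} of $(j,p)$. The $j$-th variable of pool $c$ is $(j,c+\sigma[j])$. Let $f_\sigma$ be the hard function for this partition.

\begin{lemma}\label{lem:simulate}
There are $\Lambda=2^{O(k)}$ with $\Lambda\ge2\|F^*\|_\infty+1$, and a randomized circuit of size $2^{O(k\log k)}$ that maps an instance to a pair $(x,z)$ with $|z|\le1$. For instances that satisfy Lemma~\ref{lem:eval}, up to statistical distance $2^{-d}$, the point $x$ is uniform and
\[
\E_x\left|\E[z\mid x]-\frac\gamma\Lambda\big(1-f_\sigma(x)-F^*(x)\big)\right|\le2^{-d}.
\]
\end{lemma}

\begin{proof}
Order the pools, and let $\Pi_c(x)=\prod_{c'<c}F(x^{c'})\prod_{c'>c}F_0(x^{c'})$. Telescoping gives $1-f_\sigma-F^*=\sum_cH(x^c)\Pi_c(x)$. For $J\subseteq[L]$ of size $t$ and $y,y'\in\zo^L$, put
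\[
H_J(y',y)=\chi_J(y')\,H(y'_1,\dots,y'_{\max J},y_{\max J+1},\dots,y_L).
\]
Then $\chi_J(y)\E_{y'}[H_J(y',y)]$ is the sum of $\hat H(S)\chi_S(y)$ over the sets $S$ whose $t$ smallest elements form $J$. The coefficients of $H$ of degree less than $t$ are at most $2^{-k^2}$, and $|\Pi_c|\le e^{\eta n}=2^{O(k)}$. Hence, pointwise,
\begin{equation}\label{eq:expand}
1-f_\sigma(x)-F^*(x)=\sum_{c,J}\chi_J(x^c)\,\E_{y'}[H_J(y',x^c)]\,\Pi_c(x)\pm2^{O(k)-k^2}.
\end{equation}
The circuit samples one summand. Let $\delta=k^{-3}$ and $\Lambda_0=6e^{2\eta n}$.
\begin{enumerate}
\item Choose $c$, $J$ and $y'$ uniformly. Make each variable in the rows of $J$ \emph{active}, independently with probability $\delta$. Give each variable that is not active a uniform value $x_{j,p}$. Give each active variable a uniform $\vartheta^0_{j,p}\in\Z_q$.
\item Define the following function of $\sigma$. If some variable $(j,c+\sigma[j])$ with $j\in J$ is not active, then $\Psi(\sigma)=0$. Otherwise,
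\[
\Psi(\sigma)=\frac{H_J(y',x^c)\,\tilde\Pi_c}{\Lambda_0}\prod_{j\in J}\omega^{\vartheta^0_{j,c+\sigma[j]}}.
\]
Here $\tilde\Pi_c$ is obtained from the Fourier expansion of $\Pi_c$ by a substitution in the rows of $J$: replace $\chi_i$ by $0$ if $i$ is active, and by $\chi_i(x)/(1-\delta)$ if it is not. Neither $H_J(y',x^c)$ nor $\tilde\Pi_c$ reads an active variable.
\item Replace $\Psi(\sigma)$ by $0$ whenever $|\Psi(\sigma)|>1$. Apply Lemma~\ref{lem:eval} to obtain $(\ba,z)$.
\item For each active variable, set $\vartheta_{j,p}=\vartheta^0_{j,p}+\langle\ba_j,p-c\rangle$. Then set $x_{j,p}=1$ with probability $\frac12(1+\cos(2\pi\vartheta_{j,p}/q))$, independently. Output $(x,z)$.
\end{enumerate}
The quantity $\tilde\Pi_c$ is a product over pools, and each factor can be computed by multilinear interpolation from $2^t$ values of $F$ or $F_0$. So the circuit has size $2^{O(k\log k)}$.

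We first bound the effect of the truncation in Step 3. The factors of $\tilde\Pi_c$ that come from $F_0$ have product at most $e^{2\eta n}$. A factor that comes from $F$ is at most $(1-\delta)^{-t}\le2$ in absolute value. By monotonicity, it equals $1$ unless $G$ accepts the pool when its coordinates in $J$ are set to $1$. Call such a pool \emph{exceptional}. By Theorem~\ref{thm:gadget}, the pools are exceptional independently, each with probability
\[
\sum_{Q\subseteq J}\hat G(Q)\le1-(1-\mu)(1-\eta)^t+2^{t-k^2}\le2\mu .
\]
If at most $k^2$ pools are exceptional, then $|\Psi(\sigma)|\le1$, since $(1-\delta)^{-tk^2}\le3$. So the expected absolute change in $\Psi(\sigma)$ caused by truncation is at most $\sum_{r>k^2}(4\mu B)^r/r!\le2^{-k^2}$.

Now assume that $(\ba,z)$ has exactly the properties in Lemma~\ref{lem:eval}. The values $\vartheta_{j,p}$ are uniform and independent of $\ba$. So $x$ is uniform and independent of $c$, $J$, $y'$ and the active set. By \eqref{eq:shares},
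\[
\omega^{\langle\ba,\sigma\rangle}\prod_{j\in J}\omega^{\vartheta^0_{j,c+\sigma[j]}}=\prod_{j\in J}\omega^{\vartheta_{j,c+\sigma[j]}}.
\]
An active variable $i$ satisfies $\E[\omega^{\vartheta_i}\mid x]=\chi_i(x)/2$. The conditional expectation of this product given $x$ is therefore $2^{-t}\chi_J(x^c)$.

The $t$ relevant variables of pool $c$ are all active with probability $\delta^t$. Independently of that, averaging $\tilde\Pi_c$ over the active set in the other pools gives $\Pi_c(x)$. Thus, apart from truncation, $\E[z\mid x]$ is $\gamma/\Lambda$ times the sum in \eqref{eq:expand}, where
\[
\Lambda=2\Lambda_0(2/\delta)^tB\tbinom Lt=2^{O(k)}.
\]
The lemma follows because $d=o(k^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
We use the noise rate $\frac12-\frac1{16\Lambda}$. Suppose that a learner for this rate runs in time $T\le2^{d^\kappa}$, and let $T'=T+\lceil\Lambda n\rceil^2$.

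For a guess $\gamma'\in[\frac12,1]$, we produce an example as follows. Draw $(x,z)$ from Lemma~\ref{lem:simulate}, and draw a label $y\in\zo$ with
\[
\E[(-1)^y\mid x,z]=\frac{\mathrm{Re}\,z}{4\gamma'}+\frac{F^*(x)-1/2}{4\Lambda}.
\]
The right side lies in $[-1,1]$. Up to statistical distance $O(2^{-d})$ per example, there are two cases.
\begin{itemize}
\item On a real instance with $\gamma'=\mathrm{Re}\,\gamma$, we get $\E[(-1)^y\mid x]=(-1)^{f_\sigma(x)}/(8\Lambda)$. These are examples of $f_\sigma$ with the stated noise rate. A successful hypothesis $h$ has correlation $\E[(-1)^y(1-2h(x))]\ge C\log n/(4\Lambda\sqrt n)$.
\item On a null instance, for every $\gamma'$, we get $\E[(-1)^y\mid x]=(F^*(x)-\frac12)/(4\Lambda)$. By \eqref{eq:flat}, every hypothesis has correlation at most $C\log n/(16\Lambda\sqrt n)$ when $C$ is large.
\end{itemize}
The distinguisher tries every $\gamma'$ on a grid of spacing $1/(100T')$. For each guess it runs the learner and estimates the correlation of the hypothesis on $\lceil\Lambda n\rceil^2$ fresh examples. It accepts if some estimate exceeds $C\log n/(8\Lambda\sqrt n)$.

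In total it draws $O(T'^2)=2^{o(d)}$ examples, so the statistical errors add up to $o(1)$. By Hoeffding's inequality, with probability $1-o(1)$ all the estimates are accurate to within $1/(\Lambda\sqrt n)$. Replacing $\mathrm{Re}\,\gamma$ by the nearest grid point changes the law of $T'$ examples by at most $1/100$. So the distinguisher accepts real instances with probability at least $0.6$, and null instances with probability $o(1)$.

Its size is $\mathrm{poly}(T)\cdot2^{O(k\log k)}$, and by assumption this exceeds $2^{d^\kappa}$. Since $\kappa>\frac12$, we have $k\log k=o(d^\kappa)$. Hence $\log T=\Omega(d^\kappa)=\Omega((\log n/\log\log n)^{2\kappa})$.
\end{proof}

\section{Applications}\label{sec:apps}
It remains to express Theorem~\ref{thm:sq} in terms of size, influence and real-valued error.

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
Let $w$ be a large integer. Choose $n_0$ with $\log n_0=\Theta(w/\log w)$, small enough that the formulas in $\cC_{n_0}$ have width at most $w$ and size at most $2^w$. By Theorem~\ref{thm:sq}, learning them with error $1/3$, on any number $n\ge n_0$ of variables, has SQ complexity $2^{\Omega(w^2/\log^3w)}$.

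Part 1 follows with $w=\lfloor\log_2s\rfloor$.

For part 2, note that a DNF of width $w$ has at most $w$ pivotal coordinates at each satisfying input. Its total influence is therefore at most $2w$, and we take $w=\lfloor I/2\rfloor$.

For part 3, take $w=\lfloor1/(4\eps)\rfloor$ and use the embedding of \cite{FV15}. For a monotone DNF $f=\bigvee_Ax_A$ of width at most $w$, let
\[
g(x)=\max\Big\{\max_A\frac1{|A|}\sum_{i\in A}x_i,\ \ \Big(1-\frac1w\Big)\max_ix_i\Big\}.
\]
This is an XOS function with range $[0,1]$. It equals $1-(1-f(x))/w$ for $x\ne\mathbf0$, and it vanishes at $\mathbf0$. So $g(x)$ is a fixed function of $(x,f(x))$, and every statistical query to $g$ is a statistical query to $f$ with the same tolerance. If $\|h-g\|_1\le\eps$, then $1-w(1-h)$, clipped to $[0,1]$, has error at most $w\eps+2^{-n}\le1/3$ for $f$. The bound for $\ell_2$ error follows because $\|h-g\|_1\le\|h-g\|_2$.
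\end{proof}

\end{document}
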